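\documentclass[12pt]{amsart}
\usepackage{amssymb}
\def\R{\mathbb{R}}
\def\bC{\mathbf{C}}
\def\cH{\mathcal{H}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Int}{int}
\theoremstyle{plain}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Nonexistence of triple junctions]{Nonexistence of triple junctions in the sharp interface limit of the two-dimensional Allen--Cahn equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{$2020$ {\it Mathematics Subject Classification.\/} Primary 35B25, Secondary 35J61, 49Q20.}

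\begin{abstract}
We study bounded energy solutions of the Allen--Cahn equation
$$
\epsilon^2\Delta u_\epsilon=W'(u_\epsilon)
$$
on a surface, where $W$ is an even double-well potential. As $\epsilon\to0$, the energy concentrates on a stationary geodesic net with integer multiplicities.

We prove that this net has {\em no triple junction}, whatever the multiplicities. In fact, at each vertex either two geodesics cross, or any two consecutive angles add up to less than $\pi$. No stability or Morse index bound is assumed. As a consequence, for every $k\ge3$ an open set of balanced configurations of $2k$ rays is not attained by the ends of any entire solution. For the quartic potential we also exclude triple junctions at almost every time in the planar parabolic problem. In three dimensions triple junctions do occur.
\end{abstract}
\maketitle

\section{Introduction}
The subject of this paper is the limit $\epsilon\to0$ of the Allen--Cahn equation
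\begin{equation}\label{AC}
\epsilon^2\Delta_g u_\epsilon=W'(u_\epsilon),\qquad |u_\epsilon|\le1,
\end{equation}
on a smooth Riemannian surface $(M,g)$, for example a planar domain. The potential $W$ is smooth and even, $W(\pm1)=0$, $W''(\pm1)>0>W''(0)$, and $W'$ is negative in $(0,1)$ and positive in $(1,\infty)$. We normalize it by $\int_{-1}^1\sqrt{2W}=1$. The normalized multiple of $(1-s^2)^2$ will be called the quartic potential.

The equation describes the coexistence of two phases, and it serves as a regularization of length in min-max theory. Formally the energy measures
$$
\mu_\epsilon=\Big(\frac\epsilon2|\nabla u_\epsilon|^2+\frac1\epsilon W(u_\epsilon)\Big)\,d\mathrm{vol}_g
$$
concentrate on geodesics.

J. Hutchinson and Y. Tonegawa \cite{HT} proved that every locally finite limit $\mu$ of these measures is a stationary integral varifold (see \cite{Gua,Man} for manifolds). By a theorem of W. Allard and F. Almgren \cite{AA}, $\mu$ is therefore a geodesic net. Its tangent cone at a vertex is
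\begin{equation}\label{cone}
\bC=\sum_{i=1}^N m_i\,\cH^1\llcorner\{tv_i:t>0\},\qquad \sum_{i=1}^N m_iv_i=0,
\end{equation}
with distinct unit vectors $v_i$ and positive integers $m_i$. The phase changes exactly across the rays of odd multiplicity, so $\sum m_i$ is even.

More is known when the Morse index is controlled. Limits of stable solutions in the plane have no vertices \cite{Ton}. C. Mantoulidis \cite{Man} showed that solutions of index one produce at worst a crossing of two geodesics. For the sine-Gordon potential and bounded index, O. Chodosh and C. Mantoulidis \cite{CM} proved that the net is a union of immersed geodesics. Their proof rests on the classification of Y. Liu and J. Wei \cite{LW}, which uses the integrability of that particular equation.

Examples of vertices come from entire solutions with $2k$ ends, see \cite{ACM,DKPW,KLP}. As F. Bethuel points out in \cite[Remark 2]{Bet}, the known scalar constructions give an even number of rays, while triple junctions are a basic feature of systems \cite{BGS}. Parity does not explain this difference. Three rays at $120^\circ$, each of multiplicity two, satisfy all the conditions above, and so does a triple junction with multiplicities $3,4,5$. This raises the question whether the scalar equation can produce a triple junction, and more generally whether balancing and parity are the only local restrictions on $\mu$. To our knowledge this has been open for the quartic potential even under a bound on the index. The answer is negative for every $W$:

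\begin{thma}
Let $u_{\epsilon_j}$ solve \eqref{AC} with $\epsilon_j\to0$, and suppose that $\mu_{\epsilon_j}\to\mu$ as Radon measures. Then at every vertex of $\mu$ the tangent cone \eqref{cone} has one of the following two properties.\\
1) It is a crossing: $N=4$ and, after relabeling, $v_3=-v_1$, $v_4=-v_2$, $m_3=m_1$, $m_4=m_2$.\\
2) Every open half plane $\{x\cdot\omega>0\}$ contains at least two of the $v_i$.\\
In particular $\mu$ has no triple junction.
\end{thma}

Property 2) means that any two consecutive angles add up to less than $\pi$, and it forces $N\ge5$. Thus every vertex with four edges is a crossing.

The obstruction is not confined to higher multiplicity. Let $X_k$ be the set of $2k$-tuples of distinct unit vectors in $\R^2$ with sum zero. The directions of the ends of a $2k$-ended entire solution belong to $X_k$ (see \cite{Gui,Wang}), and for the quartic potential every element of $X_2$ is attained \cite{KLP}. This fails for all larger $k$.

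\begin{thmb}
For each $k\ge3$ there is a non-empty open subset of $X_k$ on which the cone $\sum_{i=1}^{2k}\cH^1\llcorner\{tv_i:t>0\}$ is not a limit of energy measures of solutions of \eqref{AC} in any neighborhood of $0\in\R^2$. In particular no entire solution has ends with these directions.
\end{thmb}

Our proof also applies to the Brakke flows which T. Ilmanen \cite{Ilm} obtained from the parabolic equation.

\begin{thmc}
Let $W$ be quartic, let $\Omega\subset\R^2$ be open and let $J$ be an open interval. Suppose that $|u_j|\le1$ and $\partial_tu_j=\Delta u_j-\epsilon_j^{-2}W'(u_j)$ in $\Omega\times J$, where $\epsilon_j\to0$. Suppose also that the energy measures converge to Radon measures $\mu^t$, in the sense that $\mu_j^t(\varphi)\to\mu^t(\varphi)$ in $L^1_{\rm loc}(J)$ for each $\varphi\in C_c(\Omega)$. Then for almost every $t$, each tangent cone of $\mu^t$ at each point of its support is a line with multiplicity or has property 1) or 2).
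\end{thmc}

These results are specific to two dimensions. We show in Section \ref{three} that for every cone \eqref{cone} with $N\ge 3$ and $\sum m_i$ even, $\bC\times\R$ is a limit of solutions in the unit ball of $\R^3$.

Our main tool is a potential for the stress-energy tensor. For entire solutions this function was introduced by P. Smyrnelis \cite{Smy}, and K. Wang \cite{Wang} used its convexity to prove uniqueness of the blow-down. In Section \ref{pot} we construct a convex substitute for local solutions. Its gradient image near a vertex is close to the polygon with normals $v_i$ and side lengths $m_i$. We then blow up the set on which the gradient takes prescribed values inside this polygon. This yields either an entire solution with the same cone, or a finite net whose vertices have smaller mass. An elementary parity argument and induction on the mass complete the proof.

\section{Notation}\label{notation}
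We write $B_r(x)$ for an open disc, $B_r=B_r(0)$, and $\cof S=(\tr S)I-S$ for a symmetric $2\times2$ matrix $S$. The perimeter of a compact convex set $K$ is $\per K$, segments being counted twice. It is strictly increasing under inclusion. The support function of $K$ is $h_K$.

A {\em cone} is a measure of the form \eqref{cone}, and $\sum m_i$ is its {\em mass}. It is a {\em line} if $N=2$, and it is {\em spread} if it has property 2) of Theorem A. A {\em net} is a measure $\mu=\theta\,\cH^1\llcorner\Gamma$ on an open subset of $\R^2$ which coincides, near each point of its support $\Gamma$, with a cone centered at that point. The point is a {\em vertex} if this cone is not a line. The unit normal of $\Gamma$ is $\nu$.

We denote the subdifferential of a convex function $V$ by $\partial V$, and use the following standard facts.

(C1) The quantity $r^{-1}\Delta V(B_r(x))=\int_{S^1}\partial_r^-V(x+r\omega)\,d\omega$ is non-decreasing in $r$. If $V\ge V(0)=0$, then the Lipschitz constant of $V$ in $B_{r/2}$ is at most $Cr^{-1}\Delta V(B_r)$.

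(C2) If $V$ is Lipschitz on $\R^2$, then $K(V):=\overline{\partial V(\R^2)}$ is compact and convex. As $R\to\infty$, we have $V(R\,\cdot)/R\to h_{K(V)}$ and $R^{-1}\Delta V(B_R)\nearrow\per K(V)$.

(C3) If $q\in\Int\partial V(y)$, then $q\notin\partial V(x)$ for $x\ne y$.

(C4) We call $V$ a {\em potential} of the net $\mu$ if $D^2V=\nu\otimes\nu\,\mu$. Then $V$ is locally affine off $\Gamma$, and $\nabla V$ jumps by $\theta\nu$ across an edge. If \eqref{cone} is the cone of $\mu$ at $y$, then $\partial V(y)$ is the polygon with outer normals $v_i$ and side lengths $m_i$. This polygon determines the cone, its perimeter is the mass of the cone, and it has interior points exactly when $y$ is a vertex.

\section{An upper bound for the discrepancy}
For stationary solutions in Euclidean domains the next estimate is \cite[Proposition 3.3]{HT}. The proof is a variant of the argument given there, which goes back to L. Modica \cite{Mod}.

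\begin{lem}\label{disc}
Let $|u|\le1$ and $\partial_tu=\Delta_gu-\epsilon^{-2}W'(u)$ in an open set $O\subset M\times\R$, where $\epsilon\le1$. Then on each compact $K\subset O$,
$$
\frac\epsilon2|\nabla u|^2-\frac1\epsilon W(u)\le C,
$$
with $C$ independent of $u$ and $\epsilon$.
\end{lem}
\begin{proof}
Choose an open set $O'$ with $K\subset O'\subset\subset O$. Interior estimates give $\epsilon|\nabla u|\le C_0$ on $\overline{O'}$. Fix a smooth $\zeta$ with $\zeta=0$ on $K$ and $\zeta=C_0$ on $\partial O'$. Multiply the metric and the time variable by $\epsilon^{-2}$, and put $L=\Delta-\partial_t$. Then
$$
Lu=W'(u),\quad|\nabla u|\le C_0,\quad|\nabla\zeta|\le C\epsilon,\quad|L\zeta^2|+|\mathrm{Ric}|\le C\epsilon^2 .
$$
Let $\delta=\Lambda\epsilon$, $G(s)=W(s)+\delta(2-s^2)$ and
$$
\Phi=\tfrac12|\nabla u|^2-G(u)-\zeta^2 .
$$
The constants below do not depend on $\Lambda$. We have $\Phi<0$ on $\partial O'$. Suppose that $\Phi$ has a positive maximum in $O'$. At the maximum point,
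$$
|\nabla u|^2\ge2W+2\delta+2\zeta^2,\qquad D^2u\,\nabla u=G'\nabla u+2\zeta\nabla\zeta .
$$
Hence $|D^2u|\ge|G'|-C\epsilon$, and so $|D^2u|^2\ge G'^2-2C\epsilon|G'|$. By Bochner's formula and $uW'(u)\le0$,
\begin{align*}
0\ge L\Phi&\ge|D^2u|^2+(W''-G'')|\nabla u|^2-G'W'-C\epsilon^2\\
&\ge G'(G'-W')+2\delta|\nabla u|^2-C\epsilon|G'|-C\epsilon^2\\
&\ge\delta\,(2|uW'|+4W)+4\delta^2-C\epsilon|W'|-C\epsilon\delta-C\epsilon^2 .
\end{align*}
Since $2|sW'(s)|+4W(s)\ge c|W'(s)|$ on $[-1,1]$ with $c>0$, the last line is positive for large $\Lambda$, which is a contradiction. For such $\Lambda$ we get $\frac12|\nabla u|^2-W(u)\le2\Lambda\epsilon$ on $K$. Scaling back proves the lemma.
\end{proof}

\section{Convergence}
To treat Theorems A and C together we consider, in planar domains, smooth solutions of
\begin{equation}\label{gen}
\epsilon\Delta u-\frac{a(x)}\epsilon W'(u)=f,\qquad|u|\le1,
\end{equation}
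where $a>0$ and {\em either $f=0$, or $a=1$ and $W$ is quartic}. The first case is \eqref{AC} in isothermal coordinates, $g=a|dx|^2$. We set
$$
e=\frac\epsilon2|\nabla u|^2+\frac a\epsilon W(u),\quad
\xi=\frac\epsilon2|\nabla u|^2-\frac a\epsilon W(u),\quad
A=\epsilon\nabla u\otimes\nabla u-\xi I .
$$
Then $\tr A=2aW(u)/\epsilon=e-\xi$. The matrix $\cof A=eI-\epsilon\nabla u\otimes\nabla u$ is the stress-energy tensor, and differentiation gives
\begin{equation}\label{force}
\Div\cof A=F:=\frac{W(u)}\epsilon\nabla a-f\nabla u .
\end{equation}

\begin{defn}
A sequence $(u_j,\epsilon_j,a_j,f_j)$ of solutions of \eqref{gen} with $\epsilon_j\to0$ is {\em admissible} in $\Omega$ if the following holds in each $\Omega'\subset\subset\Omega$. The functions are defined for large $j$, the measures $\mu_j=e_j\,dx$ are bounded, and
$$
a_j\to1\ \hbox{ in }C^\infty,\qquad\epsilon_j^{-1}\int_{\Omega'} f_j^2\to0,\qquad\sup_{\Omega'}\xi_j^+\to0 .
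$$
A cone $\bC$ is a {\em limit cone} if $\mu_j\to\bC$ for some admissible sequence in $B_2$.
\end{defn}

The {\em rescaling} of a solution at the point $x$ and the scale $r$ is
$$
\big(u(x+r\,\cdot),\ \epsilon/r,\ a(x+r\,\cdot),\ rf(x+r\,\cdot)\big).
$$
It solves \eqref{gen} and has the energy measure $r^{-1}\mu(x+r\,\cdot)$. On corresponding domains, both $\epsilon^{-1}\int f^2$ and $\sup\xi^+$ are multiplied by $r$.

We quote the compactness theorem in the form we need. For $f_j=0$ it is \cite[Theorem 1]{HT}, stated for varying metrics in \cite[Theorem 2.5]{Man}. For $a_j=1$ it is due to M. R\"oger and R. Sch\"atzle \cite[Sections 4 and 5]{RS}. They prove that a mere bound on $\epsilon_j^{-1}\int f_j^2$ gives an integral varifold in the limit, whose squared $L^2$ norm of curvature is at most $\liminf\epsilon_j^{-1}\int f_j^2$. That a stationary integral $1$-varifold is a net is proved in \cite[Section 3]{AA}.

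\begin{prop}\label{compact}
Every admissible sequence has a subsequence for which $\mu_j$ converges to a net $\mu=\theta\,\cH^1\llcorner\Gamma$, $\xi_j\to0$ in $L^1_{\rm loc}$, and $A_j\,dx\to\nu\otimes\nu\,\mu$. If $f_j=0$, we may also assume that $u_j\to\pm1$ locally uniformly off $\Gamma$, and then the sign changes across an edge exactly when $\theta$ is odd.
\end{prop}

\begin{lem}\label{cones}
The following are limit cones:\\
1) the tangent cones of the measure $\mu$ in Theorem A,\\
2) for almost every $t$, the tangent cones of $\mu^t$ in Theorem C,\\
3) the cones at the points of a net which is the limit of an admissible sequence,\\
4) every cone which is a limit of limit cones.
\end{lem}
\begin{proof}
1) Take isothermal coordinates centered at the point, with $a(0)=1$. By Lemma \ref{disc}, $\xi_j\le C$ near $0$. If $r_j\to0$ sufficiently slowly, the rescalings at $0$ and scale $r_j$ are admissible in $B_2$, and their energy measures converge to the tangent cone.

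2) Along a subsequence, $\mu_j^t\to\mu^t$ for almost every $t$. For $\varphi\in C_c^\infty(\Omega\times J)$, integrating $\partial_t(\varphi^2e_j)$ gives
$$
\iint\varphi^2\epsilon_j(\partial_tu_j)^2=\iint2\varphi\,\partial_t\varphi\,e_j-2\epsilon_j\varphi\,\partial_tu_j\,\nabla\varphi\cdot\nabla u_j .
$$
By Young's inequality the left side is bounded. Put $f_j=\epsilon_j\partial_tu_j(\cdot,t)$. By Fatou's lemma, for almost every $t$ and each $\Omega'\subset\subset\Omega$ the quantity $\epsilon_j^{-1}\int_{\Omega'}f_j^2$ is bounded along a subsequence. By \cite{RS}, $\mu^t$ is then an integral varifold with curvature in $L^2_{\rm loc}$, so its tangent cones have the form \eqref{cone}. Lemma \ref{disc} bounds $\xi_j$ from above. We conclude as in 1), taking the $r_j$ among the scales which define the given tangent cone.

Assertion 3) follows by rescaling at a fixed small scale, and 4) by choosing a diagonal sequence.
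\end{proof}

\section{Construction of convex potentials}\label{pot}
In this section we fix a limit cone $\bC$ and an admissible sequence with $\mu_j\to\bC$ in $B_2$. In general $A_j$ is neither non-negative nor a Hessian. We correct both defects by a term which is small at every scale.

\begin{prop}\label{potential}
After passing to a subsequence, there are convex functions $U_j$ on $B_1$ with $U_j(0)=0$, and numbers $\eta_j\to0$, such that\\
1) $D^2U_j=A_j+E_j$, where $E_j\ge0$ and $\tr E_j(B_r(x))\le\eta_jr$ whenever $B_r(x)\subset B_1$,\\
2) the $U_j$ are uniformly Lipschitz in $B_{1/2}$, and $\mu_j(B_r(x))\le Cr$ whenever $B_r(x)\subset B_{1/2}$,\\
3) $U_j\to h_P$ uniformly in $B_{1/2}$, where $P$ is a polygon with the outer normals $v_i$ and the side lengths $m_i$ of $\bC$.
\end{prop}
\begin{proof}
1) By \eqref{force} and the Cauchy--Schwarz inequality,
$$
\int_{B_1}|F_j|\le C\|\nabla a_j\|_{L^\infty(B_1)}\,\mu_j(B_1)+\Big(2\mu_j(B_1)\,\epsilon_j^{-1}\!\int_{B_1}f_j^2\Big)^{1/2}\to0 .
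$$
For a unit vector $\omega$, the matrix-valued measure
$$
S_{y,\omega}=\omega\otimes\omega\ \cH^1\llcorner\{y+t\omega:t>0\}
$$
is non-negative and has divergence $\omega\delta_y$. Put $\omega_j=-F_j/|F_j|$ where $F_j\neq0$, and
$$
S_j=\int_{B_1\cap\{F_j\ne0\}}|F_j(y)|\,S_{y,\omega_j(y)}\,dy .
$$
Then $\Div S_j=-F_j$ in $B_1$. A ray meets $B_r(x)$ in length at most $2r$, so $\tr S_j(B_r(x))\le2r\int_{B_1}|F_j|$. Let $\kappa_j=\sup_{B_1}\xi_j^+$ and $E_j=\cof S_j+\kappa_jI$. This measure satisfies the bounds in 1).

The symmetric matrix $\cof(A_j+E_j)$ is divergence free in $B_1$. Two applications of Poincar\'e's lemma therefore give a distribution $U_j$ with $D^2U_j=A_j+E_j$. Since $A_j+\kappa_jI\ge0$, $U_j$ is a convex function. We subtract an affine function to achieve $U_j\ge U_j(0)=0$.

2) The numbers $\Delta U_j(B_1)$ are bounded, so (C1) gives the Lipschitz bound. Moreover $e_j=\tr A_j+\xi_j\le\Delta U_j$, and the formula in (C1) gives the bound for $\mu_j$.

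3) A subsequence converges uniformly in $B_{1/2}$. By 1) and Proposition \ref{compact} the limit is a potential of $\bC$. It vanishes at $0$, so it equals $h_P$ by (C4).
\end{proof}

\begin{lem}\label{blowup}
Let $x_j\to0$ and $r_j\to0$. Along a subsequence,
$$
V_j(y)=\frac{U_j(x_j+r_jy)-U_j(x_j)}{r_j}
$$
converges locally uniformly to a convex Lipschitz function $V$ on $\R^2$ with $K(V)\subset P$. Moreover:\\
1) If $r_j/\epsilon_j\to\infty$, then $V$ is a potential of a net in $\R^2$ all of whose cones are limit cones.\\
2) If $r_j=\epsilon_j$, then there is a solution of $\Delta v=W'(v)$ in $\R^2$ with $|v|\le1$ and
\begin{equation}\label{entirepot}
D^2V=\nabla v\otimes\nabla v+\big(W(v)-\tfrac12|\nabla v|^2\big)I .
\end{equation}
\end{lem}
\begin{proof}
The $V_j$ are uniformly Lipschitz. Subgradients of $U_j$ at points tending to $0$ can accumulate only in $\partial h_P(0)=P$. Hence $V(y)-V(y')\le h_P(y-y')$ for all $y,y'$, which means that $K(V)\subset P$.

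Let $(\tilde u_j,\tilde\epsilon_j,\tilde a_j,\tilde f_j)$ be the rescaling at $x_j$ and scale $r_j$. By Proposition \ref{potential}, for fixed $R$ and large $j$, its energy in $B_R$ is at most $CR$, and the total variation of $D^2V_j-\tilde A_j$ in $B_R$ is at most $\eta_jR$. Thus $\tilde A_j\to D^2V$ as distributions.

In case 1) the rescaled sequence is admissible in $\R^2$, and we apply Proposition \ref{compact} and Lemma \ref{cones} 3). In case 2) we have $\tilde\epsilon_j=1$, $\tilde a_j\to1$ and $\tilde f_j\to0$ in $L^2_{\rm loc}$. So $\tilde u_j$ is bounded in $W^{2,2}_{\rm loc}$, and a subsequence converges in $W^{1,2}_{\rm loc}$ and locally uniformly to an entire solution $v$. This gives \eqref{entirepot}.
\end{proof}

\section{Entire solutions}
We need to know that the blow-down of the solution $v$ in Lemma \ref{blowup} has multiplicity one. For solutions of finite Morse index this was proved by K. Wang \cite{Wang}. We have no information on the index, and argue by convexity instead.

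\begin{prop}\label{entire}
Let $\Delta v=W'(v)$ in $\R^2$ with $|v|\le1$, and let $V$ be a convex Lipschitz function satisfying \eqref{entirepot}. If $Q=K(V)$ has interior points, then $Q$ is a polygon with an even number of sides, each of length one.
\end{prop}
\begin{proof}
Modica's inequality \cite{Mod} states that every bounded entire solution satisfies $\frac12|\nabla v|^2\le W(v)$. The energy density of $v$ is therefore at most $2W(v)=\Delta V$, and the blow-downs $v(R\,\cdot)$, with $\epsilon=1/R\to0$, are admissible in $\R^2$. By Proposition \ref{compact} and (C2), their energy measures converge to a net with potential $h_Q$. As $h_Q$ is homogeneous, this net is a cone and $Q=\partial h_Q(0)$ is a polygon.

We first show that
\begin{equation}\label{lower}
V\ge h_Q-C\quad\hbox{in }\R^2 .
\end{equation}
Let $q$ be a corner of $Q$, and let $\omega$ be a unit vector near which $h_Q(x)=q\cdot x$. By Proposition \ref{compact} there is $\rho>0$ such that $|v|\to1$ uniformly in $B_{\rho t}(t\omega)$ as $t\to\infty$. In these discs $\Delta(1-|v|)\ge c(1-|v|)$, and comparison with a radial solution gives $1-|v(t\omega)|\le Ce^{-c't}$. Since $0\le D^2V\le2W(v)I$, the matrix $D^2V(t\omega)$ decays exponentially. The function $V(t\omega)-t\omega\cdot\nabla V(t\omega)$ has the derivative $-t\,\omega\cdot D^2V(t\omega)\omega$, so it has a finite limit $c_q$. Also $\nabla V(t\omega)\to q$ by (C2). Letting $t\to\infty$ in
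$$
V(x)\ge V(t\omega)+\nabla V(t\omega)\cdot(x-t\omega),
$$
we obtain $V(x)\ge q\cdot x+c_q$. This proves \eqref{lower}.

Now take a side of $Q$, of length $m\in\mathbb N$. After a rotation and the subtraction of a linear function from $V$, this side is $\{0\}\times[0,m]$ and its outer normal is $(1,0)$. Then
$$
\partial_1V\le0,\qquad V(x)\ge m\max(x_2,0)-C .
$$
Therefore, as $s\to\infty$, $V(x_1+s,x_2)$ decreases to a finite convex function $\phi(x_2)\ge m\max(x_2,0)-C$. In particular $\int_\R\phi''\ge m$.

Along a sequence $s\to\infty$, the translates $v(x_1+s,x_2)$ converge in $C^2_{\rm loc}$ to an entire solution $w$, and \eqref{entirepot} holds with $\phi,w$ in place of $V,v$. Its first diagonal entry reads
$$
0=(\partial_1w)^2+\big(W(w)-\tfrac12|\nabla w|^2\big).
$$
Both terms are non-negative. Hence $w=w(x_2)$, $|w'|=\sqrt{2W(w)}$ and $\phi''=(w')^2$. If $w'$ vanishes at a point, then $w=\pm1$ there and $w$ is constant, by uniqueness for $w''=W'(w)$. So $w$ is monotone in any case, and
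$$
m\le\int_\R(w')^2=\int_\R\sqrt{2W(w)}\,|w'|\le1 .
$$

Thus all rays of the blow-down have multiplicity one. By Proposition \ref{compact} the sign changes across each of them, so their number is even.
\end{proof}

\section{Nonexistence of triple junctions}
We begin with two geometric lemmas. The first one is the place where parity enters.

\begin{lem}\label{parity}
A cone with $2k\ge4$ rays, all of multiplicity one, is a crossing if $k=2$ and is spread if $k\ge3$.
\end{lem}
\begin{proof}
Four distinct unit vectors with sum zero are the sides of a rhombus. This settles $k=2$.

We claim that for every $k\ge2$, each {\em closed} half plane $\{x\cdot\omega\ge0\}$ contains at least two of the vectors. Suppose that this fails for $\omega=(1,0)$. As the sum is zero, the half plane contains exactly one vector $(c,s)$. The others are $(-c_i,\pm\sqrt{1-c_i^2})$, where
$$
c_i>0,\qquad\sum_{i=1}^{2k-1}c_i=c\le1 .
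$$
The function $\psi(t)=1-\sqrt{1-t^2}$ is strictly convex on $[0,1]$ and $\psi(0)=0$. Hence $\sum\psi(c_i)<\psi(c)=1-|s|$. A sum of an odd number of signs has modulus at least one, so
$$
|s|=\Big|\sum_{i=1}^{2k-1}\pm\big(1-\psi(c_i)\big)\Big|\ge1-\sum_{i=1}^{2k-1}\psi(c_i)>|s| .
$$
This contradiction proves the claim.

Let now $k\ge3$ and $H=\{x\cdot\omega>0\}$. If at most one of the vectors lies on $\partial H$, then a suitable small rotation of $\overline H$ contains the same vectors as $H$, and the claim applies. If two of them lie on $\partial H$, they are opposite. We remove them and apply the claim to the remaining $2k-2\ge4$ vectors.
\end{proof}

The second lemma uses the integrality of the multiplicities at infinity, much as \cite{AA} uses their discreteness near a point.

\begin{lem}\label{finite}
Let $V$ be a Lipschitz potential of a net $\mu$ in $\R^2$. Let $P\supset K(V)$ be a convex polygon with interior points and with integer perimeter. If $\per K(V)>\per P-1$, then $K(V)=P$ and $\mu$ has finitely many vertices.
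\end{lem}
\begin{proof}
Let $\ell=\per K(V)$. We consider only radii $R$ for which $\partial B_R$ contains no vertex and is transversal to $\Gamma$. This excludes countably many values. Let $n(R)\in\mathbb Z$ be the sum of $\theta$ over $\Gamma\cap\partial B_R$. The coarea formula and (C2) give
$$
\int_0^Rn(r)\,dr\le\mu(B_R)\le\ell R .
$$
On the other hand, the length of a segment with unit tangent $\tau$ is the increment of $x\cdot\tau$ along it. When we sum over the edges in $B_R$ with their multiplicities, the contributions of the vertices cancel by balancing. Hence $\mu(B_R)\le R\,n(R)$. Since $\mu(B_R)/R\to\ell$, the two inequalities show that $\liminf_{R\to\infty}n(R)=\ell$. So $\ell$ is an integer, which forces $\ell=\per P$ and $K(V)=P$. Moreover $n(R)=\ell$ for arbitrarily large $R$.

For each corner $q$ of $P$ choose a unit vector $\omega_q$ near which $h_P(x)=q\cdot x$. By (C2), $R^{-1}\mu(B_{\rho R}(R\omega_q))\to0$ for small $\rho>0$. By (C1), $\mu(B_r(x))\ge r$ for all $x\in\Gamma$ and $r>0$. Consequently $R\omega_q\notin\Gamma$ for all large $R$. So $\nabla V(R\omega_q)$ is eventually constant, and thus equal to its limit $q$.

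Fix a large $R$ with $n(R)=\ell$. By (C4), as $x$ runs through $\partial B_R$, the sets $\partial V(x)$ trace out a closed polygonal path of length $n(R)=\per P$. This path visits all corners of $P$ in cyclic order. By the triangle inequality it is the boundary of $P$.

Suppose that $y$ is a vertex with $|y|>R$. Choose $p\in\Int\partial V(y)\subset\Int P$, and $t>0$ such that $p+ty$ lies on the boundary of $P$. Then $p+ty\in\partial V(x)$ for some $x\in\partial B_R$. The monotonicity of $\partial V$ gives $ty\cdot(x-y)\ge0$, which is impossible as $|x|<|y|$. Hence all vertices lie in $B_R$.
\end{proof}

\begin{prop}\label{split}
Let $\bC$ be a limit cone which is not a line. Then one of the following holds.\\
1) $\bC$ has an even number of rays, all of multiplicity one.\\
2) There is a net $\mu$ in $\R^2$ with finitely many vertices such that $R^{-1}\mu(R\,\cdot)\to\bC$ as $R\to\infty$, and the cone at each vertex of $\mu$ is a limit cone of smaller mass than $\bC$.
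\end{prop}
\begin{proof}
Let $U_j$ and $P$ be as in Proposition \ref{potential}. The polygon $P$ has interior points and integer perimeter. Choose a compact convex set $D\subset\Int P$ with $\per D>\per P-1$, and let
$$
Z_j=\{x\in B_1:\partial U_j(x)\cap D\ne\emptyset\}.
$$
There is $\delta>0$ such that $h_P(x)-q\cdot x\ge\delta|x|$ for all $q\in D$. Given $\rho\in(0,1/2)$, it follows that for large $j$ all the convex functions $U_j(x)-q\cdot x$, $q\in D$, vanish at $0$ and are positive on $\partial B_\rho$. They attain their minima, and do so only in $B_\rho$. Thus for large $j$ the set $Z_j$ is compact, it shrinks to the origin as $j\to\infty$, and
\begin{equation}\label{cover}
D\subset\partial U_j(Z_j).
\end{equation}
Choose $x_j,x_j'\in Z_j$ such that $d_j=|x_j-x_j'|$ is the diameter of $Z_j$. Along a subsequence we are in one of two cases.

Case 1: $d_j/\epsilon_j$ is bounded.

Apply Lemma \ref{blowup} with $r_j=\epsilon_j$. The rescaled sets $Z_j$ stay bounded, so \eqref{cover} passes to the limit and $D\subset K(V)\subset P$. By Proposition \ref{entire}, $K(V)$ is a polygon with an even number of sides of length one. Its perimeter is an integer larger than $\per P-1$. Hence $K(V)=P$, and 1) holds.

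Case 2: $d_j/\epsilon_j\to\infty$.

Apply Lemma \ref{blowup} with $r_j=d_j$. Then $V$ is a potential of a net $\mu$ whose cones are limit cones, and again $D\subset K(V)\subset P$. By Lemma \ref{finite}, $\mu$ has finitely many vertices and $K(V)=P$. By (C2), $R^{-1}\mu(R\,\cdot)\to\Delta h_P=\bC$.

We may assume that $(x_j'-x_j)/d_j\to z$, where $|z|=1$. Both $\partial V(0)$ and $\partial V(z)$ meet $D\subset\Int P$. If $\partial V(y)=P$ for some $y$, then (C3) gives $0=y=z$, which is absurd. So at every vertex $y$ the polygon $\partial V(y)$ is a proper subset of $P$ and has smaller perimeter. By (C4) this is 2).
\end{proof}

In view of Lemma \ref{cones}, the next theorem contains Theorems A and C.

\begin{thm}\label{main}
Every limit cone is a line, a crossing, or spread.
\end{thm}
\begin{proof}
We use induction on the mass. Let $\bC$ be a limit cone which is not a line, and assume the theorem for all smaller masses. In case 1) of Proposition \ref{split} we conclude by Lemma \ref{parity}. In case 2), each of the finitely many vertices of $\mu$ is a crossing or spread.

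Suppose first that no vertex is spread. Then every edge continues straight through every vertex, with the same multiplicity. So $\mu$ is a sum of complete straight lines, finitely many by its linear growth, and $\bC$ is the sum of the parallel lines through $0$. If these have two distinct directions, $\bC$ is a crossing. If they have at least three, $\bC$ is spread.

Suppose next that some vertex is spread, and let $\omega$ be a unit vector. Among the spread vertices choose one, $y$, which maximizes $y\cdot\omega$. Two edges leave $y$ in distinct directions $v,v'$ with $v\cdot\omega>0$ and $v'\cdot\omega>0$. By the choice of $y$, every vertex on the half line $\{y+tv:t>0\}$ is a crossing. Hence the whole half line lies in the support of $\mu$, and the same is true for $v'$. Since $R^{-1}\mu(R\,\cdot)\to\bC$, both $v$ and $v'$ are directions of $\bC$. As $\omega$ was arbitrary, $\bC$ is spread.
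\end{proof}

For Theorem B we have to split multiple rays.

\begin{lem}\label{dense}
Every cone of mass $2k$ which is not a line is a limit of cones with $2k$ rays of multiplicity one.
\end{lem}
\begin{proof}
List the directions with repetitions as $w=(w_1,\dots,w_{2k})$. They are not all parallel, so the sum map $(S^1)^{2k}\to\R^2$ is a submersion at $w$, and its zero set $Y$ is a manifold near $w$. Consider a nearby point of $Y$ with $w_\alpha=w_\beta$ for some $\alpha\ne\beta$. Turning $w_\alpha$ and $w_\beta$ with opposite angular velocities defines a vector tangent to $Y$ and transversal to $\{w_\alpha=w_\beta\}$. So near $w$ each of the finitely many sets $\{w_\alpha=w_\beta\}$ is nowhere dense in $Y$.
\end{proof}

\begin{proof}[Proof of Theorem B]
For $k\ge3$ there is a non-degenerate triangle with side lengths $2,k-1,k-1$. Its outer normals, with these multiplicities, form a triple junction $\bC$ of mass $2k$. By Theorem \ref{main} it is not a limit cone. By Lemma \ref{cones} 4), no cone in some open neighborhood of $\bC$ is a limit cone. The elements of $X_k$ whose cones lie in this neighborhood form an open set, which is non-empty by Lemma \ref{dense}. Lemma \ref{cones} 1) now gives the first assertion. The second follows because the blow-downs of a $2k$-ended solution converge to the cone over its ends.
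\end{proof}

\section{Triple junctions in three dimensions}\label{three}
Here we combine two known constructions to show that Theorem A has no analogue in $\R^3$.

The first is H. Karcher's family of saddle towers (\cite{Kar}, see also \cite{PT}). For $k\ge2$ and every $(v_1,\dots,v_{2k})\in X_k$ there is a properly embedded minimal surface in $\R^3$, periodic in $x_3$, which has $2k$ ends in the quotient, asymptotic to vertical half planes with the directions $v_i$.

The second is a theorem of F. Pacard and M. Ritor\'e \cite{PR}. Suppose that a smooth domain in a closed Riemannian manifold is bounded by a minimal hypersurface without non-zero Jacobi fields. Then for small $\epsilon$ there are solutions of \eqref{AC} which converge to $1$ inside and to $-1$ outside the domain, and whose energy converges to the area of the hypersurface. By the lower bound of the energy by the perimeter in each open set, the energy measures then converge to the area measure.

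\begin{prop}
Let $\bC$ be a cone of even mass which is not a line. Then the product measure $\bC\times\mathcal L^1$ is a limit of energy measures of solutions of \eqref{AC} in the Euclidean unit ball of $\R^3$.
\end{prop}
\begin{proof}
In this proof balls are three-dimensional. Rescaled saddle towers converge to the union of their asymptotic half planes. By Lemma \ref{dense} and a diagonal argument, it therefore suffices to approximate in $B_1$ the area measure of a given properly embedded minimal surface $\Sigma$.

Intersect one side of $\Sigma$ with a ball $B_R$, $R>3$, whose boundary is transversal to $\Sigma$, and round off the edge. This gives a smooth bounded domain whose boundary $N$ agrees with $\Sigma$ in $B_3$. We regard it as a subset of a large flat torus. Let $d$ be the signed distance to $N$, let $\pi$ be the nearest point projection, and let $H=\Delta d|_N$. Choose a smooth $\chi\ge0$ on $N$ which is positive exactly on $N\setminus\overline{B_2}$. Put
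$$
\varphi_t=\big(-\tfrac12(H\circ\pi)\,d+t\,(\chi\circ\pi)\,d^2\big)\zeta(d),
$$
where $\zeta$ is a cut-off function with small support, equal to $1$ near $0$.

The metric $e^{2\varphi_t}|dx|^2$ is Euclidean in $B_1$. The surface $N$ is minimal for it, because $H+2\partial_d\varphi_t=0$ on $N$. The second variation operator of $N$ is $J_0+4t\chi$, where $J_0$ does not depend on $t$. No component of $N$ lies in $\overline{B_2}$, as $\R^3$ contains no closed minimal surface. By unique continuation, the form $\int_N\chi\psi^2$ is therefore positive definite on $\ker J_0$. Hence $J_0+4t\chi$ is invertible for small $t>0$. We apply \cite{PR} and restrict the solutions to $B_1$.
\end{proof}

\begin{rem}
By a diagonal argument, tangent flows of the flows in Theorem C again satisfy its hypotheses. So a static triple junction is not a tangent flow at any point of space-time.

Theorem A gives a necessary condition, and we do not determine which spread cones occur. The condition is not sufficient: the cones of Theorem B are spread by Lemma \ref{parity}. We do not know whether a limit cone can have exactly five rays.
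\end{rem}

\end{document}
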